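\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rev}{\mathrm{rev}}

\title{Minimum $k$-Cut in Directed Graphs:\\
A Deterministic Polynomial-Time Algorithm for Every Fixed $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the directed Minimum $k$-Cut problem, we delete arcs of least total
capacity from a digraph so that at least $k$ strongly connected components
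remain. Undirected Minimum $k$-Cut is the special case of symmetric digraphs.
That case has long been known to be polynomial for fixed $k$, and it can be
solved in $\widetilde O_k(n^{k-1})$ time for $k\ge3$~\cite{Vau26}. For general
digraphs, to our knowledge, no polynomial-time algorithm was known for any
$k\ge3$.

We give a deterministic algorithm for directed Minimum $k$-Cut running in
\begin{equation*}
n^{O(k^3)}
\end{equation*}
time. The same bound holds for every \emph{global multicut} problem, in which
we choose $k$ terminals freely and must destroy all paths between prescribed
ordered pairs of them. In particular, Global Bicut and
$(s,*,t)$-Linear-$3$-Cut are solvable in polynomial time. B\'erczi,
Chandrasekaran, Kir\'aly, Lee, and Xu~\cite{BCKLX19} approximated these two
problems within factors $2-1/448$ and $3/2$ and left their complexity open.

The algorithm has two components. First, we prove that the $k$ sides of an
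optimum solution can be ordered so that each is obtained from its predecessor
by one intersection and one union with sets from an explicit family of
polynomial size. Second, once these sets are guessed, the cost of the whole
solution is a directed cut function of the first side, so one minimum-cut
computation finds an optimum.
\end{abstract}

\tableofcontents

\section{Introduction}

The directed Minimum $k$-Cut problem asks for a cheapest set of arcs whose
deletion leaves a capacitated digraph with at least $k$ strongly connected
components. For $k=2$ this is the directed global minimum cut, which reduces
to maximum flow. Replacing each edge of an undirected graph by two opposite
arcs turns undirected Minimum $k$-Cut into the directed problem, with the same
optimum value.

The undirected case is well understood. Goldschmidt and Hochbaum~\cite{GH94}
proved that it is polynomial for every fixed $k$, although separating three
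prescribed terminals is NP-hard~\cite{DJPSY94}. Their exponent was $O(k^2)$.
Random contraction~\cite{KS96} and tree packing~\cite{Tho08} lowered it to
about $2k$, and Gupta, Harris, Lee, and Li~\cite{GHLL22} lowered it to $k$.
Building on~\cite{LV26}, Vaughn~\cite{Vau26} recently reached exponent $k-1$
deterministically for polynomially bounded capacities. Polynomial-time
algorithms for fixed $k$ are also known in undirected
hypergraphs~\cite{CXY21,CC22}.

Much less is known in digraphs, where prescribed terminals cause hardness even
sooner. Making two given vertices mutually unreachable is
NP-hard~\cite{GVY94}, and the Unique Games Conjecture rules out any
approximation factor below $2$~\cite{CM17,Lee17}. B\'erczi, Chandrasekaran,
Kir\'aly, Lee, and Xu~\cite{BCKLX17,BCKLX19} studied whether the freedom to
choose the terminals helps, as it does in undirected graphs. In \emph{Global
Bicut}, some two vertices must become mutually unreachable. In
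\emph{$(s,*,t)$-Linear-$3$-Cut}, the vertices $s$ and $t$ are given, and all
$s$--$r$, $r$--$t$, and $s$--$t$ paths must be destroyed for some vertex $r$.
This second problem is a rooted form of directed Minimum $3$-Cut. They
obtained approximation factors $2-1/448$ and $3/2$, respectively, and left
open whether the problems are NP-hard. We are not aware of a later exact
polynomial-time algorithm for either.

The fast undirected algorithms rely on there being few cheap cuts. For
example, the reduction in~\cite{Vau26} lists $O_k(n)$ candidates for one
optimum side and recurses. Digraphs admit no such counting bound. Join $s$ to
$t$ by $n-2$ paths, each with two unit arcs, and add the reverse of every arc
with a large capacity. The resulting digraph has $2^{n-2}$ global minimum
cuts.

\paragraph{Our results.}
We solve all of these global problems by one algorithm. Let $H$ be a loopless
digraph on $[k]:=\{1,\ldots,k\}$, called the \emph{pattern}. An arc set $F$ is
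an \emph{$H$-cut} of $G$ if there are distinct vertices $r_1,\ldots,r_k$ such
that $G-F$ has no path from $r_i$ to $r_j$ for any arc $ij$ of $H$.

\begin{theorem}[Minimum $H$-cut]
\label{thm:main}
Given an $n$-vertex capacitated digraph and a pattern $H$ on $k\le n$
vertices, a minimum-capacity $H$-cut can be found deterministically in
$n^{O(k^3)}$ time.
\end{theorem}

A transitive tournament gives directed Minimum $k$-Cut, and a complete digraph
asks for $k$ mutually unreachable vertices.

\begin{corollary}[Directed $k$-cut and bicut]
\label{cor:main}
For every fixed $k$, one can find in deterministic polynomial time
\begin{enumerate}[(a)]
\item a cheapest arc set whose deletion leaves at least $k$ strongly connected
components, and
\item a cheapest arc set whose deletion leaves $k$ mutually unreachable
vertices.
\end{enumerate}
In particular, Global Bicut and $(s,*,t)$-Linear-$3$-Cut are solvable in
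polynomial time.
\end{corollary}

The exponent must grow with $k$ unless $\mathrm{FPT}=\mathrm{W}[1]$, already
for undirected graphs~\cite{DEFPR03}. It also matters that we delete arcs:
the vertex-deletion version of Global Bicut is hard to approximate under the
Unique Games Conjecture~\cite{BCKLX17}. Our exponent is large even for $k=2$,
and we leave open whether $n^{O(k)}$ time is possible.

\paragraph{Pieces and scales.}
An optimum $H$-cut consists of the arcs leaving $k$ sets $X_1,\ldots,X_k$,
where $X_i$ is the set still reachable from $r_i$. We call these sets its
sides. A piece of a side $X$ is a nonempty set that we consider removing from
$X$ or adding to $X$. Its cost is the capacity of the new arcs this would cut.
The scale $\sigma(X)$ is the least cost at which $X$ has $28k$ disjoint pieces
of the same kind.

One side and $k$ disjoint pieces already give $k$ mutually unreachable
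vertices, one in each piece. Comparing this solution with the optimum has two
consequences. The optimum arcs that do not leave $X$ have total capacity at
most $k\sigma(X)$. Also, after a few pieces are moved, $X$ is within an
additive $O(k\sigma(X))$ of a minimum cut between $O(k)$ terminals. These
errors can be tiny compared with the optimum value.

\paragraph{One side determines the next.}
Let $X$ and $X'$ be sides with $\sigma(X')\le\sigma(X)=\sigma$, and suppose
for illustration that $X\subseteq X'$. Taking sources in the pieces of $X$ and
sinks in the pieces of $X'$ makes both sets near-minimum cuts of a single flow
problem. Only $O(k\sigma)$ units of flow can then pass through
$X'\setminus X$. On the other hand, the definition of the scale says that this
region has few disjoint subsets of out-capacity below $\sigma$. The flow can
therefore exhaust its capacity in only $O(k)$ places, and we put further sinks
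there. After $O(k)$ rounds of adding terminals, a threshold on the flow value
obtained by making $x$ a source distinguishes $x\in X$ from
$x\in X'\setminus X$.

The outcome, for arbitrary pairs of sides, is a formula
\[
 X=I\cup(X'\cap J),
\]
where $I$ and $J$ can each be computed from a list of $O(k^2)$ vertices.

\paragraph{Completion by one minimum cut.}
Sort the sides by scale and guess $I$ and $J$ for each consecutive pair. Every
side is now a function of the first one, for which exponentially many choices
remain. Each vertex copies its membership in the first side for an initial
segment of the order and is fixed afterwards. Because initial segments are
nested, the objective is an ordinary directed cut function of the first side,
and we minimize it directly.

Several ingredients come from earlier work. Recovering sets from minimum cuts
between a few guessed terminals is the method of~\cite{GH94,CC22}. Building a
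cheap solution from an excess of cheap sets is the idea behind the counting
bounds of~\cite{GHLL22} and the overflow certificates of~\cite{Vau26}. Our
sinks are placed using a min--max theorem from directed source
location~\cite{IMAHIF03,BBF05}.

\paragraph{Organization.}
Section~\ref{sec:pieces} derives near-minimum terminal cuts from cheap pieces.
Section~\ref{sec:separation} shows how to recognize the region between two
nested sets. Section~\ref{sec:algorithm} proves the structure theorem and
gives the algorithm. Appendix~\ref{app:hitting} proves the source-location
lemma for completeness. Appendix~\ref{app:consequences} derives
Corollary~\ref{cor:main} and an extension to labelings by partial orders.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Conventions.}
Throughout, $G=(V,E,c)$ is a digraph with $n\ge k\ge2$ vertices and
nonnegative integer capacities written in binary. Parallel arcs are merged and
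loops are discarded. Running times count arithmetic operations on integers of
polynomial length. All constants hidden in $O(\cdot)$ are absolute.

\paragraph{Graph and cut notation.}
Write $\overline X:=V\setminus X$. For disjoint $A,B\subseteq V$, let $c(A,B)$
be the total capacity of the arcs from $A$ to $B$. Let $\delta(X)$ be the set
of arcs leaving $X$, and let $d(X):=c(\delta(X))$. We allow $X=\emptyset$ and
$X=V$. The function $d$ is submodular, and both $\delta(X\cap X')$ and
$\delta(X\cup X')$ are contained in $\delta(X)\cup\delta(X')$. For
$A\subseteq B$,
\begin{equation}
\label{eq:nested}
 c\bigl(\delta(A)\cup\delta(B)\bigr)
 =d(A)+c(B\setminus A,\overline B)
 =d(B)+c(A,B\setminus A).
\end{equation}
A set $W$ \emph{separates $A$ from $M$} if $A\subseteq W$ and
$W\cap M=\emptyset$.

\paragraph{Terminal cuts and flows.}
An \emph{$(S,T)$-cut} is a set $Z$ with $S\subseteq Z\subseteq\overline T$.
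Let $\kappa(S,T)$ be the least value of $d(Z)$ over all $(S,T)$-cuts, or
$+\infty$ if $S\cap T\ne\emptyset$. We represent a flow from $S$ to $T$ as a
weighted collection of paths, each starting in $S$ and stopping at its first
vertex in $T$. In the residual network of a flow of value $v$, every
$(S,T)$-cut $Z$ has out-capacity exactly $d(Z)-v$.

\paragraph{Minimum $H$-cut.}
Call a tuple $(X_1,\ldots,X_k)$ of vertex sets \emph{feasible} if there are
distinct vertices $r_1,\ldots,r_k$ with $r_i\in X_i$ for all $i$ and
$r_j\notin X_i$ for all arcs $ij$ of $H$. Its members are its \emph{sides},
and its value is $c(\bigcup_i\delta(X_i))$. For a feasible tuple,
$\bigcup_i\delta(X_i)$ is an $H$-cut. Conversely, if $F$ is an $H$-cut, then
the sets reachable from its terminals in $G-F$ form a feasible tuple with
$\bigcup_i\delta(X_i)\subseteq F$. It thus suffices to find a feasible tuple
of minimum value.

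We make two normalizations. If $n<56k$, we try all $2^{nk}=2^{O(k^2)}$ tuples,
so we assume $n\ge56k$. We also give every ordered pair $uv$ of distinct
vertices the capacity $n^2c(uv)+1$, where an absent arc has $c(uv)=0$. The
added units total less than $n^2$, so an optimum tuple for the new capacities
is optimum for the old ones. Hence we assume that every ordered pair is an arc
of positive capacity.

Let $\mu$ be the least capacity of an arc set whose deletion leaves $k$
mutually unreachable vertices. Such a set is an $H$-cut for every pattern $H$
on $[k]$. Therefore \emph{an optimum tuple has value at most $\mu$}. This is
the only property of the optimum that our structural results use.

\begin{definition}[Pieces and scale]
\label{def:pieces}
Let $X\subseteq V$. An \emph{inner piece} of $X$ is a nonempty set
$Y\subseteq X$, and its cost is $c(X\setminus Y,Y)$. An \emph{outer piece} of
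$X$ is a nonempty set $Y\subseteq\overline X$, and its cost is
$c(Y,\overline X\setminus Y)$. A \emph{family} of pieces consists of pairwise
disjoint pieces that are all inner or all outer. Its cost is the sum of their
costs. A \emph{transversal} of a family consists of one vertex from each
piece.

The \emph{scale} $\sigma(X)$ is the least number $\sigma$ such that $X$ has a
family of $28k$ pieces, each of cost at most $\sigma$.
\end{definition}

The two normalizations ensure that $0<\sigma(X)<\infty$ for every $X$.

\paragraph{Reversal.}
Let $G^\rev$ be obtained by reversing all arcs. It has the same value of
$\mu$. The arcs leaving $\overline X$ in $G^\rev$ are the reverses of the arcs
leaving $X$ in $G$. The inner pieces of $X$ in $G$ are the outer pieces of
$\overline X$ in $G^\rev$, with the same costs, and likewise with inner and
outer exchanged.

\paragraph{Source location.}
We use the following min--max relation, which is proved in
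Appendix~\ref{app:hitting}.

\begin{lemma}[Hitting deficient sets \cite{IMAHIF03,BBF05}]
\label{lem:hitting}
Let $N$ be a vertex set in a capacitated digraph and let $\theta>0$. Call a
nonempty subset of $N$ deficient if its out-capacity is less than $\theta$. If
$p$ is the maximum number of pairwise disjoint deficient sets, then some set
of at most $p$ vertices of $N$ meets every deficient set.
\end{lemma}

\section{From Cheap Pieces to Near-Minimum Terminal Cuts}
\label{sec:pieces}

We begin with the exchange argument that uses the freedom to choose terminals.

\begin{lemma}[Exchange]
\label{lem:exchange}
Let $Y_1,\ldots,Y_k$ be a family of pieces of $X$ of cost $w$, and let
$R=\{y_1,\ldots,y_k\}$ be a transversal.
\begin{enumerate}[(a)]
\item If the pieces are inner, then $d(Z)\ge\mu-w$ whenever
$R\subseteq Z\subseteq X$.
\item If the pieces are outer, then $d(Z)\ge\mu-w$ whenever
$X\subseteq Z\subseteq\overline R$.
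\end{enumerate}
In particular, $d(X)\ge\mu-w$ in both cases.
\end{lemma}

\begin{proof}
In (a), put $Z_j:=Z\setminus\bigcup_{i\ne j}Y_i$. An arc leaving $Z_j$ either
leaves $Z$ or goes from $X\setminus Y_i$ to $Y_i$ for some $i$. In (b), put
$Z_j:=Z\cup Y_j$. An arc leaving $Z_j$ either leaves $Z$ or goes from $Y_j$ to
$\overline X\setminus Y_j$.

In both cases $\bigcup_j\delta(Z_j)$ has capacity at most $d(Z)+w$, and
$Z_j\cap R=\{y_j\}$. Deleting these arcs makes the vertices of $R$ mutually
unreachable, so $d(Z)+w\ge\mu$.
\end{proof}

Inner pieces protect a set against shrinking, and outer pieces protect it
against growing. With spare pieces, we can convert one kind into the other.

\begin{lemma}[Flipping pieces]
\label{lem:flip}
Suppose that $d(X)\le\mu+K$ and that $X$ has a family of pieces of cost at
most $K$. Set aside any $k$ of the pieces. Let $\mathcal Y$ be a subfamily of
the others, and let $U$ be its union.
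\begin{enumerate}[(a)]
\item If the pieces are outer, then $c(X,U)\le2K$, and $\mathcal Y$ is a
family of inner pieces of $X\cup U$ of cost at most $3K$.
\item If the pieces are inner, then $\mathcal Y$ is a family of outer pieces
of $X\setminus U$ of cost at most $3K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $w_0$ be the cost of the pieces set aside and let $w_1$ be the
cost of $\mathcal Y$. Lemma~\ref{lem:exchange}(b), applied to the pieces set
aside, gives
\[
 \mu-w_0\le d(X\cup U)\le d(X)-c(X,U)+w_1.
\]
Hence $c(X,U)\le K+w_0+w_1\le2K$. As a family of inner pieces of $X\cup U$,
the family $\mathcal Y$ pays for the arcs from $X$ to $U$ and for the arcs
between its own members. The latter have capacity at most $w_1\le K$. Part (b)
follows by reversal.
\end{proof}

The next lemma combines the two kinds of protection for a nested pair of sets.

\begin{lemma}[A common flow problem]
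\label{lem:common}
Let $S\subseteq P\subseteq Q\subseteq\overline T$ satisfy
$c(\delta(P)\cup\delta(Q))\le\mu+K$. Suppose that $d(Z)\ge\mu-K$ whenever
$S\subseteq Z\subseteq P$ or $Q\subseteq Z\subseteq\overline T$. Then
\[
 d(P)\le\kappa(S,T)+6K
 \qquad\text{and}\qquad
 c(Q\setminus P,\overline Q)\le2K.
\]
\end{lemma}

\begin{proof}
Both $d(P)$ and $d(Q)$ lie between $\mu-K$ and $\mu+K$. By~\eqref{eq:nested},
both $c(Q\setminus P,\overline Q)$ and $c(P,Q\setminus P)$ are at most $2K$.
For every $(S,T)$-cut $Z$, submodularity gives
\[
 d(Z)\ge d(Z\cap Q)+d(Z\cup Q)-d(Q)\ge d(Z\cap Q)-2K.
\]
An arc leaving $Z\cap P$ either leaves $Z\cap Q$ or goes from $P$ to
$Q\setminus P$. Thus $d(Z\cap Q)\ge d(Z\cap P)-2K\ge\mu-3K$. It follows that
$\kappa(S,T)\ge\mu-5K\ge d(P)-6K$.
\end{proof}

\section{Separating Nested Sets}
\label{sec:separation}

Throughout this section, $\sigma>0$ and $K\ge k\sigma$ are parameters of the
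analysis. The algorithm does not need to know them. Every hypothesis below
becomes weaker as $K$ increases, and we repeatedly apply a lemma with a
constant multiple of $K$ in place of $K$.

\subsection{Short Descriptions and Rigid Regions}

For $L\subseteq V$, form $G_L$ by adding a new vertex $t$ and changing the
head of every arc from $\overline L$ to $L$ into $t$. A set $Z\subseteq V$ has
out-capacity
\[
 d_L(Z)=d(Z)+c(Z\setminus L,Z\cap L)
\]
in $G_L$. Let $\kappa_L(S,T)$ be the least value of $d_L(Z)$ over all
$(S,T)$-cuts $Z\subseteq V$, or $+\infty$ if there are none. For disjoint $S$
and $T$, this is the maximum flow value from $S$ to $T\cup\{t\}$ in $G_L$. For
$z\in V$, define the \emph{threshold set}
\[
 W(L,S,T,z):=
 \bigl\{x\in V:\kappa_L(S\cup\{x\},T)\le\kappa_L(S\cup\{z\},T)\bigr\}.
\]

\begin{definition}[Description length]
\label{def:length}
A \emph{description} is an expression built from explicit lists of vertices by
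complement, union, intersection, and the threshold operation in $G$ or in
$G^\rev$. In a threshold operation, $L$ is given by a description and $S,T,z$
are listed explicitly. The \emph{length} $\ell(W)$ of a set $W$ is the least
number of symbols in a description of $W$, where a vertex counts as one
symbol.
\end{definition}

There are $n^{O(p)}$ descriptions with at most $p$ symbols, and each can be
evaluated using $O(pn)$ maximum flows. Thus all sets of length at most $p$ can
be listed in $n^{O(p)}$ time.

\begin{definition}[Rigidity]
\label{def:rigid}
Let $N\subseteq N'\subseteq V$. We call $N$ \emph{$K$-rigid in $N'$} if, for
every $p$, all pairwise disjoint nonempty sets $Y_1,\ldots,Y_p\subseteq N$
satisfy
\[
 \sum_{j=1}^p c(Y_j,N'\setminus Y_j)\ge p\sigma-K.
\]
When $N'=N$, we simply call $N$ \emph{$K$-rigid}.
\end{definition}

\subsection{Threshold Separation}

The following lemma recognizes a rigid region lying between two near-minimum
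cuts. On a first reading one may take $L=\emptyset$. A nonempty $L$ is needed
only in the last case of Lemma~\ref{lem:nested}.

\begin{lemma}[Threshold separation]
\label{lem:threshold}
Let $S\subseteq P\subseteq Q\subseteq\overline T$ with $|S|=|T|=k$. Let
$L\subseteq V$ and $N:=Q\setminus(P\cup L)$. Suppose that
\begin{enumerate}[(i)]
\item $d(P)\le\kappa(S,T)+K$;
\item $c(Q\setminus P,\overline Q)\le K$;
\item $c(P\setminus L,P\cap L)\le K$;
\item $N$ is $K$-rigid in $N\cup L$.
\end{enumerate}
Then a set of length $\ell(L)+O((K/\sigma)^2)$ separates $P$ from $N$.
\end{lemma}

\begin{proof}
We subtract a large flow that avoids $N$, show that few sinks suffice against
any remaining flow, and then add terminals in rounds.

\smallskip\noindent\emph{Step 1: subtracting a large flow.}
Take a maximum flow from $S$ to $T$ in $G$. Its value is the flow leaving $P$
minus the flow entering $P$. By (i), at most $K$ units enter $P$. A path that
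visits $Q\setminus P$ must leave that set, either into $P$ or into
$\overline Q$. By (ii), such paths have total weight at most $2K$. Discard
them, and stop each remaining path at $t$ if and when it first uses an arc
from $\overline L$ to $L$. This gives a flow from $S$ to $T\cup\{t\}$ in $G_L$
that avoids $N$ and has value $v_0\ge d(P)-3K$.

Let $D$ be the residual network of this flow. Every $(S,T)$-cut
$Z\subseteq V$ has out-capacity $d_L(Z)-v_0$ in $D$. By (iii), the
out-capacity of $P$ in $D$ is at most $4K$. The arcs with tail in $N$ are the
same in $D$ as in $G_L$, with the same capacities. Their heads lie in
$N\cup\{t\}\cup P\cup\overline Q$, because every other vertex belongs to $L$.

\smallskip\noindent\emph{Step 2: placing sinks.}
Let $S\subseteq S'\subseteq P$ and $T\subseteq T'\subseteq T\cup N$. We claim
that there is a set $R\subseteq N$ with $|R|\le20K/\sigma$ such that
\begin{equation}
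\label{eq:sinks}
 \kappa_L(S'\cup\{x\},T'\cup R)\ge\kappa_L(S',T')+\sigma/2
 \qquad\text{for every }x\in N.
\end{equation}

Let $\psi$ be a maximum flow from $S'$ to $T'\cup\{t\}$ in $D$. Its value is
$\kappa_L(S',T')-v_0$. This is at most $4K$, since $P$ is an $(S',T')$-cut.
For $Y\subseteq N$, let $\nu(Y)$ be the flow of $\psi$ on arcs that enter $Y$
from outside $N$. Every visit of a path to $N$ ends in one of three ways.
\begin{enumerate}
\item The path stops in $N$ or moves to $t$. Such visits have total weight at
most the flow value, and hence at most $4K$.
\item The path moves into $P$. The flow entering $P$ is at most the flow
leaving $P$, which is at most $4K$.
\item The path moves into $\overline Q$. By (ii), such visits have total
weight at most $K$.
\end{enumerate}
Consequently $\nu(N)\le9K$.

Take the residual network of $\psi$ in $D$, and let $d'$ denote out-capacity
in its subgraph induced by $N\cup\{t\}$. For $Y\subseteq N$,
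\[
 d'(Y)=c\bigl(Y,(N\cup L)\setminus Y\bigr)
 -\psi\bigl(Y,(N\setminus Y)\cup\{t\}\bigr)+\psi(N\setminus Y,Y).
\]
No path starts in $Y$ or leaves $t$. The total flow leaving $Y$ is therefore
at most $\psi(N\setminus Y,Y)+\nu(Y)$, which gives
\[
 d'(Y)\ge c\bigl(Y,(N\cup L)\setminus Y\bigr)-\nu(Y).
\]
Suppose that $p$ disjoint nonempty subsets of $N$ each have $d'$-value below
$\sigma/2$. Summing the last inequality and using (iv) yields
$p\sigma/2\ge p\sigma-10K$, so $p\le20K/\sigma$. By Lemma~\ref{lem:hitting},
some $R\subseteq N$ with $|R|\le20K/\sigma$ meets every nonempty
$Y\subseteq N$ with $d'(Y)<\sigma/2$.

Now let $Z\subseteq V$ be an $(S',T'\cup R)$-cut that meets $N$. Its
out-capacity in the residual network of $\psi$ is $d_L(Z)-\kappa_L(S',T')$.
This is at least $d'(Z\cap N)$, which is at least $\sigma/2$ because $Z\cap N$
is nonempty and avoids $R$. This proves~\eqref{eq:sinks}.

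\smallskip\noindent\emph{Step 3: adding terminals in rounds.}
Start with $(S',T'):=(S,T)$. In each round, take the set $R$ from Step~2. If
some $x\in P$ satisfies
\[
 \kappa_L(S'\cup\{x\},T'\cup R)\ge\kappa_L(S',T')+\sigma/2,
\]
replace $(S',T')$ by $(S'\cup\{x\},T'\cup R)$ and continue. Otherwise stop. At
all times,
\[
 d(P)-K\le\kappa(S,T)\le\kappa_L(S',T')\le d_L(P)\le d(P)+K.
\]
Hence there are at most $4K/\sigma+1$ rounds.

In the last round, the inequality in~\eqref{eq:sinks} holds for every $x\in N$
and fails for every $x\in P$. Choose $z\in P$ maximizing
$\kappa_L(S'\cup\{z\},T'\cup R)$. Then $W(L,S',T'\cup R,z)$ separates $P$ from
$N$. Since $k\le K/\sigma$, its description lists $O((K/\sigma)^2)$ vertices
in addition to the description of $L$.
\end{proof}

\subsection{Choosing the Initial Sinks}

For nested sets $A\subseteq B$, we would like to take the initial sources in
inner pieces of $A$ and the initial sinks in outer pieces of $B$. The
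available pieces may be of the wrong kind. We first remove the restriction
on $B$.

\begin{lemma}[Separation from inner pieces]
\label{lem:inner}
Let $A\subseteq B\subseteq V$, let $M:=B\setminus A$, and let $L\subseteq V$.
Suppose that
\begin{enumerate}[(i)]
\item $c(\delta(A)\cup\delta(B))\le\mu+K$;
\item $A$ has a family of $k$ inner pieces and $B$ has a family of $4k$
pieces, and each family has cost at most $K$;
\item $c(A\setminus L,A\cap L)\le K$;
\item $M\setminus L$ is $K$-rigid in $M\cup L$.
\end{enumerate}
Then a set of length $O(\ell(L)+(K/\sigma)^2)$ separates $A$ from
$M\setminus L$.
\end{lemma}

\begin{proof}
Let $S$ be a transversal of the inner pieces of $A$. By
Lemma~\ref{lem:exchange}(a),
\begin{equation}
\label{eq:supported}
 d(Z)\ge\mu-K\qquad\text{whenever }S\subseteq Z\subseteq A.
\end{equation}
If the pieces of $B$ are outer, let $T$ be a transversal of $k$ of them. By
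Lemma~\ref{lem:exchange}(b), Lemma~\ref{lem:common} applies to $P:=A$ and
$Q:=B$. Lemma~\ref{lem:threshold}, with parameter $6K$, gives the result.

Suppose that the pieces of $B$ are inner. At most $k$ of them meet $S$. Set
aside $k$ pieces including all of these, and divide the others into three
groups of $k$ pieces, with unions $U_1,U_2,U_3$. Fix $g\in\{1,2,3\}$, let $T$
be a transversal of group $g$, and put
\[
 P:=A\setminus U_g,\qquad Q:=B\setminus U_g.
\]
Then $S\subseteq P\subseteq Q\subseteq\overline T$. An arc leaving $P$ or $Q$
either leaves $A$, leaves $B$, or goes from $B\setminus U_g$ to $U_g$. Since
$c(B\setminus U_g,U_g)\le K$, we have $c(\delta(P)\cup\delta(Q))\le\mu+2K$. By
Lemma~\ref{lem:flip}(b), group $g$ is a family of outer pieces of $Q$ of cost
at most $3K$. Together with~\eqref{eq:supported} and
Lemma~\ref{lem:exchange}(b), this verifies the hypotheses of
Lemma~\ref{lem:common} with parameter $3K$.

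We conclude that hypotheses (i) and (ii) of Lemma~\ref{lem:threshold} hold
with parameter $18K$. Its hypothesis (iii) holds because $P\subseteq A$. For
its hypothesis (iv), we have $N=M\setminus(L\cup U_g)$. The sets $M\cup L$ and
$N\cup L$ differ only within $U_g$, and $c(N,U_g)\le K$. Thus $N$ is
$2K$-rigid in $N\cup L$.

We obtain a set $W_g$ separating $A\setminus U_g$ from
$M\setminus(L\cup U_g)$. Every vertex lies in at most one of $U_1,U_2,U_3$.
Therefore the set of vertices lying in at least two of $W_1,W_2,W_3$ separates
$A$ from $M\setminus L$.
\end{proof}

\subsection{Choosing the Initial Sources}

If the cheap pieces of $A$ are outer, we add some of them to $A$ and put the
sources there. This can destroy rigidity, because the rest of $B\setminus A$
may owe its out-capacity to arcs entering those very pieces. We deal with this
in two passes. The first finds a set $L$ of small length that contains the
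pieces and avoids $A$. The second treats the arcs entering $L$ as arcs to a
sink.

\begin{lemma}[Separation of nested sets]
\label{lem:nested}
Let $A\subseteq B\subseteq V$ satisfy $c(\delta(A)\cup\delta(B))\le\mu$, and
let $M:=B\setminus A$. Suppose that each of $A$ and $B$ has a family of $14k$
pieces of cost at most $K$.
\begin{enumerate}[(a)]
\item If $M$ is $K$-rigid in the graph $G$, then a set of length
$O((K/\sigma)^2)$ separates $A$ from $M$.
\item If $M$ is $K$-rigid in the graph $G^\rev$, then a set of length
$O((K/\sigma)^2)$ separates $\overline B$ from $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) is part (a) applied to $\overline B\subseteq\overline A$ in $G^\rev$.
We prove (a). If the pieces of $A$ are inner, apply Lemma~\ref{lem:inner} with
$L=\emptyset$. Assume from now on that they are outer.

\smallskip\noindent\emph{Case 1: at least $7k$ pieces of $A$ are disjoint from
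$B$.}
Set aside $k$ of these pieces, and let $U$ be the union of $k$ others. Put
$A':=A\cup U$ and $B':=B\cup U$. Then $B'\setminus A'=M$ and
$c(\delta(A')\cup\delta(B'))\le\mu+K$. By Lemma~\ref{lem:flip}(a), the set
$A'$ has a family of $k$ inner pieces of cost at most $3K$. At least $4k$
unused pieces are disjoint from $B'$, and as outer pieces of $B'$ they cost no
more than before. Apply Lemma~\ref{lem:inner} to $A'\subseteq B'$ with
$L=\emptyset$.

\smallskip\noindent\emph{Case 2: at least $7k$ pieces of $A$ meet $B$.}
Lemma~\ref{lem:exchange} gives $d(A)\ge\mu-K$, so $c(M,\overline B)\le K$
by~\eqref{eq:nested}. Replace $7k$ of these pieces by their intersections with
$M$. The only newly counted arcs go from $M$ to $\overline B$. We therefore
have a family of $7k$ outer pieces of $A$, all contained in $M$, of cost at
most $2K$.

Set aside $k$ of them, and let $U_1$ and $U_2$ be the unions of two further
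disjoint groups of $k$ pieces. By Lemma~\ref{lem:flip}(a), for $g\in\{1,2\}$
we have $c(A,U_g)\le4K$, and $A\cup U_g$ has a family of $k$ inner pieces of
cost at most $6K$.

For the first pass, put $A':=A\cup U_2$ and $B':=A\cup U_1\cup U_2$. Then
$c(\delta(A')\cup\delta(B'))\le\mu+2K$, and the $4k$ unused pieces form a
family of outer pieces of $B'$ of cost at most $2K$. The set
$B'\setminus A'=U_1$ is $3K$-rigid, because $M$ is $K$-rigid and
$c(U_1,M\setminus U_1)\le2K$. Lemma~\ref{lem:inner}, with the empty set in the
role of $L$, gives a set $W$ of length $O((K/\sigma)^2)$ that contains $A$ and
avoids $U_1$.

For the second pass, put $L:=\overline W$ and $A'':=A\cup U_1\subseteq B$. We
check the hypotheses of Lemma~\ref{lem:inner} for $A''\subseteq B$ with
parameter $6K$. We have $c(\delta(A'')\cup\delta(B))\le\mu+2K$, and both
required families of pieces are available. Since $A''\setminus L=A$ and
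$A''\cap L=U_1$, hypothesis (iii) follows from $c(A,U_1)\le4K$. Finally,
$U_1\subseteq L$ implies
\[
 (B\setminus A'')\setminus L=M\setminus L,
 \qquad
 (B\setminus A'')\cup L=M\cup L,
\]
so hypothesis (iv) follows from the rigidity of $M$. We obtain a set $W'$ of
length $O((K/\sigma)^2)$ that contains $A$ and avoids $M\setminus L=M\cap W$.
The set $W\cap W'$ separates $A$ from $M$.
\end{proof}

\section{An Algorithm for Minimum \texorpdfstring{$H$}{H}-Cut}
\label{sec:algorithm}

\subsection{One Side Determines the Next}

We now pass from nested sets to arbitrary pairs. The definition of the scale
supplies both the cheap pieces and the rigidity.

\begin{theorem}[Structure of two sides]
\label{thm:structure}
There is an absolute constant $C$ with the following property. If
$X,X'\subseteq V$ satisfy $c(\delta(X)\cup\delta(X'))\le\mu$ and
$\sigma(X')\le\sigma(X)$, then
\[
 X=I\cup(X'\cap J)
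\]
for some sets $I$ and $J$ of length at most $Ck^2$.
\end{theorem}

\begin{proof}
Put $\sigma:=\sigma(X)$, $K:=29k\sigma$, $M:=X'\setminus X$, and
$M':=X\setminus X'$. Each of $X$ and $X'$ has a family of $28k$ pieces that
cost at most $\sigma$ each. Lemma~\ref{lem:exchange} gives
$d(X),d(X')\ge\mu-k\sigma$, and hence
\begin{equation}
\label{eq:light}
 c\bigl(\delta(X')\setminus\delta(X)\bigr)\le k\sigma,
 \qquad
 c\bigl(\delta(X)\setminus\delta(X')\bigr)\le k\sigma.
\end{equation}

\smallskip\noindent\emph{The two differences are rigid.}
Let $Y_1,\ldots,Y_p\subseteq M$ be disjoint and nonempty. They are outer
pieces of $X$. By the definition of $\sigma(X)$, fewer than $28k$ of them cost
less than $\sigma$, so their total cost is at least $(p-28k)\sigma$. The arcs
counted for $Y_j$ go either to $M\setminus Y_j$ or to $\overline{X\cup X'}$.
Arcs of the second kind belong to $\delta(X')\setminus\delta(X)$.
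By~\eqref{eq:light}, the set $M$ is $K$-rigid in the graph $G$.

Similarly, disjoint nonempty subsets of $M'$ are inner pieces of $X$, and the
arcs from $X\cap X'$ to $M'$ belong to $\delta(X')\setminus\delta(X)$. The
same count shows that $M'$ is $K$-rigid in the graph $G^\rev$.

\smallskip\noindent\emph{The union or the intersection has cheap pieces.}
Consider the $28k$ pieces $Y$ of $X'$. Note that $c(M',M)\le k\sigma$
by~\eqref{eq:light}. At least one of the following holds.
\begin{enumerate}
\item The pieces are inner and $14k$ of them meet $X$. The sets $Y\cap X$ are
then inner pieces of $X\cap X'$ of no greater cost.
\item The pieces are inner and $14k$ of them lie in $M$. They are inner pieces
of $X\cup X'$, and their total cost grows by at most $c(M',M)$.
\item The pieces are outer and $14k$ of them meet $\overline X$. The sets
$Y\setminus X$ are then outer pieces of $X\cup X'$ of no greater cost.
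\item The pieces are outer and $14k$ of them lie in $M'$. They are outer
pieces of $X\cap X'$, and their total cost grows by at most $c(M',M)$.
\end{enumerate}
Thus $X\cup X'$ or $X\cap X'$ has a family of $14k$ pieces of cost at most
$K$. So do $X$ and $X'$. All arcs leaving these four sets lie in
$\delta(X)\cup\delta(X')$, so Lemma~\ref{lem:nested} applies to the nested
pairs used below.

\smallskip\noindent\emph{Constructing $I$ and $J$.}
It suffices to arrange that
\begin{equation}
\label{eq:IJ}
 M'\subseteq I\subseteq X\subseteq J\subseteq\overline M,
\end{equation}
since then $X'\cap J=X\cap X'$ and $I\cup(X\cap X')=X$.

Suppose that $X\cup X'$ has the cheap family. Lemma~\ref{lem:nested}(a),
applied to $X\subseteq X\cup X'$, gives a set $J$ separating $X$ from $M$.
Lemma~\ref{lem:nested}(b), applied to $X'\subseteq X\cup X'$, gives a set $W$
separating $\overline{X\cup X'}$ from $M'$. Then $I:=J\setminus W$ contains
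$M'$ and avoids both $M$ and $\overline{X\cup X'}$. This
proves~\eqref{eq:IJ}.

Suppose instead that $X\cap X'$ has the cheap family.
Lemma~\ref{lem:nested}(b), applied to $X\cap X'\subseteq X$, gives a set
separating $\overline X$ from $M'$. Let $I$ be its complement.
Lemma~\ref{lem:nested}(a), applied to $X\cap X'\subseteq X'$, gives a set $W$
separating $X\cap X'$ from $M$. Then $J:=I\cup W$ contains $X$ and avoids $M$,
which again proves~\eqref{eq:IJ}.

In both cases $I$ and $J$ have length $O((K/\sigma)^2)=O(k^2)$.
\end{proof}

\subsection{Completion by One Minimum Cut}

Fix sets $I_2,J_2,\ldots,I_k,J_k$. Every $Z\subseteq V$ generates a tuple by
\begin{equation}
\label{eq:generate}
 Z_1:=Z,\qquad Z_i:=I_i\cup(Z_{i-1}\cap J_i)\quad(2\le i\le k).
\end{equation}
The \emph{label} of a vertex $v$ in this tuple is $\{i:v\in Z_i\}$.

\begin{lemma}[Completion]
\label{lem:completion}
Suppose that each vertex has a given collection of permitted labels. With one
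minimum $s$--$t$ cut computation, we can find a set $Z$ minimizing
$c(\bigcup_i\delta(Z_i))$ subject to all labels being permitted, or report
that no such set exists.
\end{lemma}

\begin{proof}
For each vertex $v$, let $h(v)\in[k]$ be the largest index such that
$v\in J_i\setminus I_i$ for all $2\le i\le h(v)$. For $i\le h(v)$, we have
$v\in Z_i$ if and only if $v\in Z$. For $i>h(v)$, the membership of $v$ in
$Z_i$ does not depend on $Z$.

Consider an arc $uv$ and the condition under which it leaves $Z_i$.
\begin{enumerate}
\item If $i\le\min\{h(u),h(v)\}$, the condition is ``$u\in Z$ and
$v\notin Z$.'' This range contains $i=1$.
\item If $h(u)<i\le h(v)$, the condition is either false or ``$v\notin Z$.''
\item If $h(v)<i\le h(u)$, the condition is either false or ``$u\in Z$.''
\item If $i>\max\{h(u),h(v)\}$, the condition is a constant.
\end{enumerate}
At most one of the second and third ranges is nonempty. The disjunction over
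all $i$ is therefore one of
\[
 \text{``$u\in Z$ and $v\notin Z$,''}\qquad
 \text{``$v\notin Z$,''}\qquad
 \text{``$u\in Z$,''}\qquad
 \text{``true.''}
\]
Add new vertices $s$ and $t$, and replace $uv$ by an arc of the same capacity:
$uv$, $sv$, $ut$, or $st$, respectively. In the resulting network,
$Z\cup\{s\}$ has out-capacity exactly $c(\bigcup_i\delta(Z_i))$.

Each vertex has two possible labels, one for $v\in Z$ and one for $v\notin Z$.
If some vertex has neither label permitted, report failure. If exactly one is
permitted, identify the vertex with $s$ or $t$ accordingly. A minimum $s$--$t$
cut now gives $Z$.
\end{proof}

\subsection{The Minimum \texorpdfstring{$H$}{H}-Cut Algorithm}

Algorithm~\ref{alg:main} guesses the order of the sides, the terminals, and
the sets supplied by Theorem~\ref{thm:structure}. It never computes a piece, a
scale, or the value $\mu$.

\begin{algorithm}[H]
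\caption{$\textsc{MinimumHCut}(G,H)$}
\label{alg:main}
\begin{algorithmic}[1]
\Require A digraph $G$, normalized as in Section~\ref{sec:prelim}, and a
pattern $H$ on $k$ vertices.
\Ensure A feasible tuple of minimum value.
\State List the collection $\mathcal W$ of all vertex sets of length at most
$Ck^2$.
\For{each numbering of the vertices of $H$ by $1,\ldots,k$}
  \For{each choice of distinct vertices $r_1,\ldots,r_k\in V$}
    \State Permit for $r_j$ the labels that contain $j$ and contain no $i$
    such that $ij$ is an arc of $H$.
    \State Permit all labels for the other vertices.
    \For{each choice of $I_2,J_2,\ldots,I_k,J_k\in\mathcal W$}
      \State Apply Lemma~\ref{lem:completion}. If it returns a set $Z$, record
      the tuple~\eqref{eq:generate}.
    \EndFor
  \EndFor
\EndFor
\State \Return a recorded tuple of minimum value, in the original numbering of
$H$.
\end{algorithmic}
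\end{algorithm}

\begin{lemma}[Correctness]
\label{lem:correct}
Algorithm~\ref{alg:main} returns a feasible tuple of minimum value.
\end{lemma}

\begin{proof}
The choice of permitted labels makes every recorded tuple feasible. Fix an
optimum tuple together with its terminals, and number the vertices of $H$ so
that its sides satisfy $\sigma(X_1)\le\cdots\le\sigma(X_k)$. Its value is at
most $\mu$. Theorem~\ref{thm:structure} therefore gives
$I_i,J_i\in\mathcal W$ with $X_i=I_i\cup(X_{i-1}\cap J_i)$ for every $i\ge2$.

In the iteration with this numbering, these terminals, and these sets, the
choice $Z=X_1$ generates the optimum tuple, and all its labels are permitted.
By Lemma~\ref{lem:completion}, that iteration records a tuple of no greater
value.
\end{proof}

\begin{lemma}[Running time]
\label{lem:time}
Algorithm~\ref{alg:main} runs in $n^{O(k^3)}$ time.
\end{lemma}

\begin{proof}
The collection $\mathcal W$ has $n^{O(k^2)}$ members and is listed in
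$n^{O(k^2)}$ time. There are at most
$k!\,n^k|\mathcal W|^{2k-2}=n^{O(k^3)}$ iterations, each requiring one minimum
$s$--$t$ cut. All flows and cuts are computed by a deterministic strongly
polynomial algorithm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $k=1$ the empty set is optimum. For $k\ge2$, apply the normalizations of
Section~\ref{sec:prelim} and then Lemmas~\ref{lem:correct}
and~\ref{lem:time}. Output the original arcs that leave at least one side of
the resulting tuple.
\end{proof}

\appendix

\section{Deferred Proof of the Source-Location Lemma}
\label{app:hitting}

The following argument is essentially that of~\cite{IMAHIF03,BBF05}.

\begin{proof}[Proof of Lemma~\ref{lem:hitting}]
Write $d$ for out-capacity in the given digraph. It suffices to meet the
inclusion-minimal deficient sets.

Let $Y_1,\ldots,Y_r$ be distinct minimal deficient sets. We claim that there
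cannot be $r$ pairwise disjoint nonempty sets $Z_1,\ldots,Z_r$, each of which
is an intersection of at least two of the $Y_i$. Indeed, each $Z_j$ would be a
proper subset of a minimal deficient set, so $d(Z_j)\ge\theta$. An arc leaves
at most one $Z_j$, and if it does, then it leaves some $Y_i$. This gives the
contradiction
\[
 r\theta\le\sum_jd(Z_j)\le\sum_id(Y_i)<r\theta.
\]

Consider the graph whose vertices are the minimal deficient sets, with two
sets adjacent when they intersect. An induced cycle $Y_1,\ldots,Y_r$ with
$r\ge4$ would contradict the claim with $Z_j:=Y_j\cap Y_{j+1}$, where indices
are cyclic. Hence this graph is chordal. Its independence number is $p$, so
its vertices can be covered by $p$ cliques~\cite{Gav72}.

The members of each clique have a common vertex. Otherwise, take a minimal
subcollection $Y_1,\ldots,Y_r$ of the clique with empty intersection. Then
$r\ge3$, and the sets $Z_j:=\bigcap_{i\ne j}Y_i$ contradict the claim.
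Choosing one common vertex from each clique proves the lemma.
\end{proof}

\section{Consequences for Directed Cut Problems}
\label{app:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (a), let $H$ have the arcs $ij$ with $i<j$. The terminals of an $H$-cut
$F$ lie in distinct strongly connected components of $G-F$. Conversely, if
$G-F$ has at least $k$ such components, then representatives of $k$ of them,
listed in reverse topological order, show that $F$ is an $H$-cut. For (b), let
$H$ be the complete digraph. Global Bicut is the case $k=2$.

For $(s,*,t)$-Linear-$3$-Cut, add arcs of capacity $c(E)+1$ from every vertex
to $s$ and from $t$ to every vertex, and solve (a) with $k=3$. Given a
solution $(F,r)$ of the original problem, let $A$ and $B$ be the sets
reachable in $G-F$ from $\{s\}$ and from $\{s,r\}$. Then
$s\in A\subsetneq B$ and $t\notin B$, so no added arc leaves $A$ or $B$.
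Deleting $F$ therefore leaves at least three strongly connected components in
the enlarged graph.

In particular, an optimum solution in the enlarged graph deletes no added arc.
After its deletion, every vertex reaches $s$ and is reached from $t$. Choose
$r$ outside the components of $s$ and $t$. Then $s$ does not reach $r$, and
$r$ does not reach $t$. Also, $s$ does not reach $t$, since the remaining
graph is not strongly connected. Thus this arc set is an optimum solution of
the original problem.
\end{proof}

The same method handles labelings by a fixed partial order. Directed Minimum
$k$-Cut is the case of a chain.

\begin{corollary}[Surjective labelings by bounded posets]
Let $\Pi$ be a $k$-element poset with a least and a greatest element. A
surjection $\pi\colon V\to\Pi$ minimizing the capacity of the arcs $uv$ with
$\pi(u)\not\le\pi(v)$ can be found deterministically in $n^{O(k^3)}$ time.
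\end{corollary}

\begin{proof}
Normalize $G$ as before. For $a\in\Pi$, put $X_a:=\{v:\pi(v)\ge a\}$. The
objective equals $c(\bigcup_a\delta(X_a))$.

The optimum is at most $\mu$. To see this, delete arcs of capacity $\mu$ so
that some vertices $(r_a)_{a\in\Pi}$ become mutually unreachable. Map the
strongly connected component of $r_a$ to $a$. Map every other vertex reachable
from some $r_a$ to the greatest element, and all remaining vertices to the
least element. Every surviving arc $uv$ satisfies $\pi(u)\le\pi(v)$.

Theorem~\ref{thm:structure} therefore applies to the sets $X_a$ of an optimum.
Run Algorithm~\ref{alg:main} over all numberings of $\Pi$, permitting only
labels of the form $\{b:b\le a\}$ and requiring $r_a$ to have the label
$\{b:b\le a\}$. The recorded tuples correspond to surjections, and the proofs
of Lemmas~\ref{lem:correct} and~\ref{lem:time} apply unchanged.
\end{proof}

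\end{document}
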